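\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\V{\mathcal{V}}
\def\d{\partial}
\def\Int{\operatorname{int}}

\title{Cosphere bundles and conormals of exotic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that homeomorphic closed simply connected smooth
$4$--manifolds have contactomorphic cosphere bundles, and that their
disk cotangent bundles are Weinstein deformation equivalent. This
follows from a local statement: the cosphere bundle of a compact
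contractible $4$--manifold is determined, relative to the boundary, by
the boundary alone.

As an application, we find exotic hypersurfaces in $\R^4$, and exotic
links of $2$--spheres in closed $4$--manifolds, whose unit conormal
bundles are Legendrian isotopic.
\end{abstract}

\section{Introduction}

\subsection{Main results}

In \cite{Ng}, Ng identified degree $0$ knot contact homology with the
cord ring of the knot. Behind this invariant is a general
construction, which assigns to a manifold $X$ its contact cosphere
bundle $ST^*X$, and to a submanifold $F\subset X$ its Legendrian unit
conormal bundle $\Lambda_F\subset ST^*X$. The appendix to \cite{Ng},
by Gadgil and Ng, proposes using it for codimension $2$ submanifolds
of any manifold, and in particular for knotted surfaces. The
underlying question, which goes back to Arnold and Eliashberg, is how
much of the smooth topology of $(X,F)$ the construction remembers.

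In several settings it remembers a great deal. The conormal torus
determines a knot in $\R^3$ up to mirror image \cite{She,ENS}, and
symplectic cotangent bundles detect certain exotic spheres of high
dimension \cite{Abo,EKS}. In dimension four, the closest earlier
result that we know is due to Knapp \cite{Kna}: homeomorphic
orientable \emph{open} $4$--manifolds have symplectomorphic cotangent
bundles. That case is governed by an $h$--principle for subcritical
handles. No such principle applies directly to a closed manifold,
whose cotangent bundle is never flexible.

Our purpose is to show that, for closed simply connected
$4$--manifolds, the smooth structure is forgotten completely.

\begin{theorem}\label{thm:closed}
Let $X_0$ and $X_1$ be closed simply connected smooth $4$--manifolds.
If they are homeomorphic, then $ST^*X_0$ and $ST^*X_1$ are
contactomorphic. The Weinstein domains $D^*X_0$ and $D^*X_1$ are
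deformation equivalent if and only if $X_0$ and $X_1$ are
homeomorphic.
\end{theorem}

For example, all smooth structures on the $K3$ surface have the same
cosphere bundle, and the cosphere bundle of any homotopy $4$--sphere
is $ST^*S^4$. Theorem~\ref{thm:closed} comes from the following local
result.

\begin{theorem}\label{thm:local}
Let $C_0$ and $C_1$ be compact contractible smooth $4$--manifolds with
the same boundary $Y$, and identify collars of $Y$ in the two. Then
there is a contactomorphism $ST^*C_0\to ST^*C_1$ which is the identity
over a neighborhood of $Y$.
\end{theorem}

\noindent There need be no diffeomorphism $C_0\to C_1$ which is the
identity on $Y$; the first example was Akbulut's cork \cite{Akb}.
Because Theorem~\ref{thm:local} is local, it also applies to
submanifolds.

\begin{definition}\label{def:twist}
Let $X$ be a $4$--manifold without boundary, $B\subset X$ a closed
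$4$--ball, and $C_0,C_1\subset\Int B$ compact contractible
$4$--manifolds. Let
$\phi\colon X\setminus\Int C_0\to X\setminus\Int C_1$ be a
diffeomorphism which is the identity outside $B$. If $F\subset X$ is a
properly embedded submanifold of positive codimension, disjoint from
$C_0$, we call $\phi(F)$ a \textit{local cork twist} of $F$.
\end{definition}

\begin{theorem}\label{thm:conormal}
If $F'$ is a local cork twist of $F$, then $\Lambda_F$ and
$\Lambda_{F'}$ are Legendrian isotopic in $ST^*X$.
\end{theorem}

\begin{corollary}\label{cor:examples}
The Legendrian conormal is not a complete invariant in dimension four.
There are pairs $F,F'$ of each of the following kinds which are
topologically but not smoothly isotopic, and for which $\Lambda_F$ and
$\Lambda_{F'}$ are Legendrian isotopic:
\begin{enumerate}
\item closed connected hypersurfaces in $\R^4$;
\item links of $2$--spheres in a closed simply connected
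$4$--manifold.
\end{enumerate}
\end{corollary}

\noindent In particular, no refinement of contact homology can
distinguish these pairs.

Here is the idea of the proof. The cork theorem reduces
Theorem~\ref{thm:local} to the case where $C_0\cup_Y C_1=S^4$. We
perform contact $(+1)$--surgery on two linked fibers of $ST^*S^4$, one
over each $C_i$; the geodesic flow shows that this operation is
symmetric in $C_0$ and $C_1$. We then compare the result with
$ST^*C_i$. Up to subcritical surgeries, the comparison involves only a
neighborhood of a graph in $C_i$. Graphs do not knot in dimension
four, and this lets us change crossings in a Kirby diagram of $C_i$
until the handles cancel. Flexible Weinstein theory then removes the
subcritical surgeries.

Section~\ref{ssec:background} states the two main results that we
quote. Section~\ref{sec:cosphere} treats cosphere bundles of manifolds
with boundary and the removal of subcritical surgeries. The crossing
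change argument is in Section~\ref{sec:sutured}, and the three
theorems are proved in Section~\ref{sec:proofs}.
Section~\ref{sec:remarks} contains the examples and describes what is
left open.

\subsection{Background material}\label{ssec:background}

Contact structures are cooriented, and contactomorphisms preserve
coorientations. Legendrians come with parametrizations, which
contactomorphisms of pairs are required to respect. We write $S_x$ for
the fiber of $ST^*X$ over $x$. A \textit{subcritical surgery} on a
contact $7$--manifold is the change caused by attaching a Weinstein
handle of index $1$, $2$ or $3$. Our reference for Weinstein manifolds
is \cite{CE}, and for loose Legendrians \cite{Mur}.

Following \cite{MS}, we call a compact contractible $4$--manifold
\textit{AC} if it is built from one $0$--handle, $k$ $1$--handles and
$k$ $2$--handles, where the attaching circles are freely homotopic to
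the standard generators of $\pi_1(\#^kS^1\times S^2)$. The double of
an AC manifold is $S^4$. We use the cork theorem of
Curtis--Freedman--Hsiang--Stong \cite{CFHS} and Matveyev \cite{Mat} in
the form given by Melvin and Schwartz.

\begin{theorem}[{\cite[Theorem 1.16 and Remark 1.9]{MS}}]
\label{thm:cork}
Let $X_0,X_1$ be compact simply connected smooth $4$--manifolds which
are either closed and homeomorphic, or contractible with the same
boundary. Then we can write $X_i=E\cup_Y C_i$, relative to the
boundary, where $C_0,C_1$ are AC and $C_0\cup_Y C_1\cong S^4$. We may
take $C_1$ to be $C_0$ reglued by a diffeomorphism of $Y$, and in the
closed case we may take $E$ to be simply connected.
\end{theorem}

The second result is the Weinstein $h$--cobordism theorem of Cieliebak
and Eliashberg, relative to a Legendrian.

\begin{theorem}[\cite{CE,EGL,Cou2}]\label{thm:hcob}
Let $Y$ be a closed Legendrian in a closed simply connected contact
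$7$--manifold $V$. Let $W$ be a Weinstein cobordism from $V$ to $V'$,
built from subcritical handles followed by handles of index $4$.
Suppose that all handles are attached in the complement of $Y$, and
that those of index $4$ are attached along a link which is loose in
the complement of $Y$. If $W$ is an $h$--cobordism, then
$(V,Y)\cong(V',Y)$.
\end{theorem}

\noindent This is \cite[Corollary 14.2]{CE}, applied to the cobordism
with corners obtained by deleting a neighborhood of $Y\times[0,1]$
from $W$; the results of \cite{CE} are used in this relative form in
\cite[Section 4]{EGL} and \cite{Cou2}. Deleting the cylinder changes
neither fundamental groups nor relative homology, so the remaining
cobordism is a smooth product. Its critical points can therefore be
removed by a Weinstein homotopy fixed, up to scaling, near $V$ and the
cylinder. Gray's theorem then identifies the two ends.

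\section{Cosphere bundles revisited}\label{sec:cosphere}

\subsection{Manifolds with boundary}\label{ssec:boundary}

The cosphere bundle of a manifold with boundary can be closed up by
adding a Legendrian copy of the boundary. This is well known, but we
need an explicit model.

Let $Y$ be a closed Riemannian $3$--manifold. Give $J^1Y$ the contact
form $p\,dq-dz$, identify $Y$ with the zero section, and write $j^1f$
for the $1$--jet of a function $f$. Give $Y\times\R$ the product
metric, with coordinate $s$ on $\R$ and dual coordinate $\sigma$.

\begin{lemma}\label{lem:psi}
There is a contactomorphism
$\Psi_Y\colon J^1Y\setminus Y\to ST^*(Y\times\R)$, under which
approaching $Y$ corresponds to $s\to+\infty$, with the following
properties.
\begin{enumerate}
\item It moves base points in $Y$ a distance at most $1$, and its
value at a point depends only on the metric within that distance.
\item Let $g$ be a positive function on $Y$. As the metric on $Y$ is
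scaled up, $\Psi_Y(j^1(\pm g))$ converges smoothly to the conormal of
the hypersurface $s=-1-\log g$, cooriented toward increasing $\pm s$.
If $g$ is constant, the two are equal.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\rho=(|p|^2+z^2)^{1/2}$, and let $\Psi_0$ send $(q,p,z)$ to the
unit covector $(p/\rho,z/\rho)$ at the point $(q,-\log\rho)$. If
$\lambda$ is the canonical form, then
\[
\Psi_0^*(\lambda-d\sigma)=(p\,dq-dz)/\rho.
\]
Let $G$ move each unit covector along the geodesic flow for time
$-\sigma$. Since $\sigma$ is conserved by the flow, $G$ is a
diffeomorphism, and $G^*\lambda=\lambda-d\sigma$. Put
$\Psi_Y=G\circ\Psi_0$. The first property holds because
$|\sigma|\le1$. For the second, note that $|dg|\to0$ as the metric
grows. Thus $\rho\to g$ and $\sigma\to\pm1$ on $j^1(\pm g)$, and $G$
converges there to translation by $-1$ in $s$.
\end{proof}

For a compact $4$--manifold $X$, let $\hat X$ be $X$ with an infinite
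outer collar added, and choose a collar $\d X\times\R\subset\hat X$ of
the end.

\begin{definition}
The closed contact manifold $V_X$ is the union of $ST^*\hat X$ and
$J^1(\d X)$, glued by $\Psi_{\d X}$. It contains $\d X$ as a
Legendrian, with complement $ST^*\hat X$.
\end{definition}

We recall why standard neighborhoods of Legendrians are unique.

\begin{lemma}\label{lem:germ}
A germ of contactomorphism of $J^1Y$ along $Y$ which fixes $Y$
pointwise is isotopic to the identity through such germs.
\end{lemma}

\begin{proof}
Conjugate by $(q,p,z)\mapsto(q,tp,tz)$ and let $t\to0$. The limit is a
fiberwise linear contactomorphism over the identity of $Y$, so it has
the form $j^1u\mapsto j^1(au)$ for a positive function $a$. Now deform
$a$ to $1$.
\end{proof}

We will use two operations on a contact $7$--manifold $V$. Each is
supported in an arbitrarily small neighborhood of a Legendrian. By
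Lemma~\ref{lem:germ} and Gray's theorem, each is independent of
choices and invariant under Legendrian isotopy.

\medskip\noindent\textbf{Attaching a cobordism.}
Let $Y\subset V$ be a closed Legendrian and $T$ a cobordism from $Y$
to $Y'$. By Lemma~\ref{lem:psi}, the end of $V\setminus Y$ is
$ST^*(Y\times[N,\infty))$. Cut it along a level of $s$, glue in
$ST^*T$, and close up at $Y'$ as above. This gives a contact manifold
$V[T]$ containing the Legendrian $Y'$. By construction,
\[
V[T][T']=V[T\cup T'],\qquad V_X[T]=V_{X\cup T}.
\]
The manifold $V[T]$ is the top of the usual Weinstein cobordism
$T^*T$, which has one handle for each handle of $T$ and contains $T$
as a Lagrangian; compare \cite[Section 2]{EGL}. Indeed, the Liouville
form of that cobordism is $\lambda-d\langle p,v\rangle$, where $v$ is
a gradient-like field on $T$ equal to $\d_s$ on the collars. After
rescaling, we may assume that $v$ has small covariant derivative, so
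that the unit cosphere bundle is transverse to the Liouville field.
Over a collar, $\Psi_0$ is the Liouville holonomy from $\{s=0\}=J^1Y$
to this bundle. The geodesic flow for time $-\langle p,v\rangle$ then
converts the induced contact form to $\lambda$. In the same way, $V_X$
is the boundary of the Weinstein domain $D^*X$.

\medskip\noindent\textbf{Puncturing along a sphere.}
Let $\Sigma\subset V$ be a Legendrian $3$--sphere. Identify a
neighborhood of $\Sigma$ with the cosphere bundle of a small ball in
$\R^4$, so that $\Sigma$ is the central fiber. Delete a smaller open
ball from the base, and close up along the new boundary as above. The
parametrization of $\Sigma$ is immaterial, since every diffeomorphism
of $S^3$ is isotopic to an orthogonal one \cite{Cer}. Puncturing $V_X$
along $S_x$ gives $V_{X'}$, where $X'$ is $X$ minus an open ball
around $x$. This operation is usually called contact $(+1)$--surgery.

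\subsection{Stable equivalence}

Fix a closed $3$--manifold $Y$. By a \textit{pair} $(V,Y)$ we mean a
closed simply connected contact $7$--manifold with $c_1=0$, together
with a Legendrian embedding of $Y$.

\begin{definition}
We write $(V,Y)\prec(V',Y)$ if the second pair is obtained from the
first by a finite sequence of subcritical surgeries in the complement
of $Y$. Two pairs are \textit{stably equivalent} if they have a common
upper bound for $\prec$.
\end{definition}

A subcritical cobordism is built on its top boundary from handles of
index at least $5$. Hence the inclusion of the top boundary induces
isomorphisms on $\pi_1$, and on homology and cohomology in degrees at
most $3$.

\begin{lemma}\label{lem:confluence}
Two pairs with a common lower bound have a common upper bound.
Consequently stable equivalence is an equivalence relation.
\end{lemma}

\begin{proof}
Two isotropic spheres of dimension at most $2$ can be made disjoint by
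a small contact isotopy, and the two surgeries then commute. By
induction, two subcritical cobordisms $W,W'$ starting at $V$ can be
extended to a common one, with the homotopy type of $W\cup_VW'$. If
$V$ and the tops of $W,W'$ are simply connected with $c_1=0$, then the
same holds for this union, by the Van Kampen and Mayer--Vietoris
theorems. It therefore holds for its top boundary.
\end{proof}

The relation between subcritical surgery and Weinstein
$h$--cobordisms was studied by Courte \cite{Cou1}. We need the
following cancellation statement.

\begin{proposition}\label{prop:cancel}
If $(V_0,Y)$ and $(V_1,Y)$ are stably equivalent and $V_0,V_1$ are
homotopy spheres, then $(V_0,Y)\cong(V_1,Y)$.
\end{proposition}

\begin{proof}
Let $(A,Y)$ be a common upper bound, and let $W_i$ be the subcritical
cobordism from $V_i$ to $A$. Since $c_1=0$, the contact structure of
$A$ is trivial over any $2$--sphere, as is $TS^2\otimes\C$. By
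Gromov's $h$--principle for isotropic immersions and general position,
we can represent generators of $\pi_2(A)$ by disjoint isotropic
spheres in $A\setminus Y$ with trivial symplectic normal bundles.
After attaching $3$--handles along them, we may assume that $A$ is
$2$--connected.

Since $V_i$ is a homotopy sphere, we have
$H_k(W_i,V_i)\cong\tilde H_k(W_i)\cong\tilde H_k(A)$ for $k\le3$. As
$W_i$ has no handles of index above $3$, it follows that
$H_*(W_i,V_i)$ is free, is concentrated in degree $3$, and is
identified by inclusion with $H_3(A)=\pi_3(A)$.

Complex vector bundles over $S^3$ are trivial. The same
$h$--principle therefore represents a basis of $\pi_3(A)$ by a
Legendrian link of spheres in $A\setminus Y$. Stabilize each component
in a small Darboux chart, so that the link is loose in $A\setminus Y$.
Attach $4$--handles along it, obtaining a cobordism $W$ from $A$ to a
simply connected manifold $A'$. For both values of $i$, the union
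$W_i\cup W$ is simply connected and has no homology relative to $V_i$,
so it is an $h$--cobordism. Theorem~\ref{thm:hcob} gives
$(V_0,Y)\cong(A',Y)\cong(V_1,Y)$.
\end{proof}

\section{Sutured manifolds and crossing changes}\label{sec:sutured}

\subsection{Gluing along a sutured manifold}

A \textit{sutured manifold} will mean a compact connected
$4$--manifold $K$ with a function $f\colon\d K\to\R$ having $0$ as a
regular value. Its \textit{suture} is the surface $f^{-1}(0)$. The
Legendrians $\d K$ and $j^1f$ are disjoint in $J^1(\d K)\subset V_K$.
Up to isotopy, the link which they form depends only on the regions
where $f$ is positive and negative.

\begin{definition}
Suppose that a sutured manifold $K$ is embedded in compact
$4$--manifolds $L$ and $X$. Add collars to $L$ and $X$, so that $K$
lies in their interiors. Define $\V(K;L,X)$ by starting with $V_K$ and
attaching the cobordism $L\setminus\Int K$ along $\d K$, and the
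cobordism $X\setminus\Int K$ along $j^1f$. This contact manifold
contains the Legendrian link $\d L\sqcup\d X$.
\end{definition}

Note that $\V(K;L,X)$ bounds a Weinstein domain homotopy equivalent to
$L\cup_KX$, whose tangent bundle is the complexification of
$TL\cup TX$. If $L$ and $X$ are simply connected, then $\V(K;L,X)$ is
therefore simply connected with $c_1=0$.

Let $\Gamma$ be the suture of $K$, with a neighborhood
$\Gamma\times[-1,1]\subset\d K$ on which $f$ is the second coordinate.
Let $M$ be a $3$--dimensional cobordism built on $\Gamma$ from
$1$--handles and $2$--handles. Glue $M\times[-1,1]$ to $K$ along
$\Gamma\times[-1,1]$, and extend $f$ by the second coordinate. We call
the resulting sutured manifold a \textit{product extension} of $K$.

\begin{proposition}\label{prop:product}
Let $K'$ be a product extension of $K$, embedded in $L$ and in $X$.
Then $\V(K';L,X)$, with its link, is obtained from $\V(K;L,X)$ by
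subcritical surgeries in the complement of $\d L\sqcup\d X$.
\end{proposition}

\noindent The proof splits one Weinstein handle into two parallel
handles, joined by a third whose index is one greater. A related
splitting appears in \cite[Section 2]{EGL}.

\begin{proof}
Attaching a cobordism along a Legendrian commutes with surgeries in
its complement. We may thus assume that $L=X=K'$, and that $M$ has a
single handle, of index $k\in\{1,2\}$. Near its attaching sphere,
$\d K$ has coordinates
$(q,\xi,x)\in S^{k-1}\times\R^{3-k}\times\R$ with $f=x$.

Fix $0<\delta\ll r\ll1$. Consider the convex set of functions $w(y)$
such that $w'\le3/4$ everywhere, $w(y)=y/2$ for $|y|\ge4\delta$, and
$|w(y)|\le2\delta$ for $|y|\le4\delta$. On
$T^*(\R^k\times\R^{3-k}\times\R)$, with base coordinates $(q,\xi,x)$
and dual coordinates $(p,\eta,y)$, set
\[
z_w=-p\cdot q+\tfrac12\,\xi\cdot\eta+x\,(y-w(y)),\qquad
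\lambda_w=p\,dq+\eta\,d\xi+y\,dx-dz_w.
\]
The Liouville field of $\lambda_w$ is
\[
Z_w=-q\,\d_q+2p\,\d_p+\tfrac12(\xi\,\d_\xi+\eta\,\d_\eta)
+(1-w'(y))\,x\,\d_x+w(y)\,\d_y .
\]
It points into the handle
$H=\{|q|\le1,\ |(p,\xi,\eta,x,y)|\le r\}$ along $|q|=1$, and it points
out along the rest of $\d H$ because $\delta\ll r$. Restricting
covectors and setting $z=z_w$ gives a strict contactomorphism
\[
\{|q|=1\}\longrightarrow J^1(S^{k-1}\times\R^{3-k}\times\R).
\]
Use it to attach $(H,\lambda_w)$ to $V_K$ inside $J^1(\d K)$. The
resulting contact manifold $V_w$ depends smoothly on $w$.

If $w(c)=0$, then the Lagrangian $R_c=\{p=\eta=0,\ y=c\}$ is tangent
to $Z_w$, and it meets $\{|q|=1\}$ in $j^1(cx)$. It thus performs a
surgery on $j^1(cf)$, producing a Legendrian $\Lambda_c\subset V_w$
parametrized by $\d K'$. By linear interpolation and Gray's theorem,
$(V_w,\Lambda_0)$ is the same for all $w$ vanishing at $0$. Likewise,
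$(V_w,\Lambda_0\sqcup\Lambda_\delta)$ is the same for all $w$
vanishing at $0$ and $\delta$. We compare three choices.

For $w_0=y/2$, the handle is the standard one, and so
$(V_{w_0},\Lambda_0)=(V_{K'},\d K')$.

Next let $w_1$ vanish on $[0,\delta]$. Then
$(V_{w_1},\Lambda_0)\cong(V_{K'},\d K')$, and the Legendrians
$\Lambda_c$, $0\le c\le\delta$, are pairwise disjoint. Evaluate the
negative of the contact form on the velocity of this family at $c=0$.
Up to a positive factor, the result is $f$ outside the handle and
$-\lambda_{w_1}(\d_y)=x$ on the handle. This is a function $f'$
defining the sutured structure of $K'$. For small $c$, we therefore
have $\Lambda_c=j^1(cf'+O(c^2))$ in a standard neighborhood of
$\Lambda_0$. Hence $(V_{w_1},\Lambda_0\sqcup\Lambda_\delta)$ is
$\V(K';K',K')$ with its link.

Finally let $w_2$ vanish exactly at $0,\delta/2,\delta$, with slope
$1/2$ near $0$ and $\delta$ and negative slope at $\delta/2$. Then
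$(H,\lambda_{w_2})$ is a Weinstein cobordism with three critical
points. Those at $y=0$ and $y=\delta$ are standard handles of index
$k$, containing the Lagrangian handles $R_0$ and $R_\delta$. Passing
them produces $\V(K;K',K')$. The one at $y=\delta/2$ has index
$k+1\le3$. Its stable manifold lies in $\{0<y<\delta\}$, so it misses
$R_0$ and $R_\delta$. Thus
$(V_{w_2},\Lambda_0\sqcup\Lambda_\delta)$ is obtained from
$\V(K;K',K')$ by one subcritical surgery in the complement of the
link. Comparing $w_1$ with $w_2$ proves the proposition.
\end{proof}

\subsection{AC manifolds}

Say that a sutured manifold has a \textit{disk suture} if one of the
regions $\{f\le0\}$ and $\{f\ge0\}$ is a $3$--ball.

\begin{lemma}\label{lem:crossing}
Let $C$ be an AC manifold with a disk suture. There is a sutured
manifold $K$ with the following properties.
\begin{enumerate}
\item $C$ is a product extension of $K$.
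\item $K$ has another product extension $K_0$ which is a $4$--ball
with a disk suture.
\item If $C$ lies in the interior of a contractible $4$--manifold $X$,
then the inclusion of $K$ extends to an embedding $K_0\to\Int X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the $0$--handle of $C$ as $D\times[-1,1]$, where $D$ is a
$3$--ball and the suture is $\d D\times\{0\}$. We may assume that all
other handles are attached on the side of $\Int D\times\{1\}$, which
we identify with $\Int D$. The attaching link $\gamma$ of the
$2$--handles is homotopic to a link which cancels the $1$--handles
geometrically. After an isotopy of $\gamma$, there are thus disjoint
small balls in $D$, away from the feet of the $1$--handles, such that
changing one crossing in each ball gives a link isotopic to the
cancelling link.

Let $D_0\subset\Int D$ be the union of balls around the feet of the
$1$--handles, thin tubes around the arcs of $\gamma$ in $D$, and
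enough further tubes to make $D_0$ connected. Let $K$ be
$D_0\times[-1,1]$ together with all the $1$--handles and $2$--handles
of $C$, with suture $\d D_0\times\{0\}$. Then
\[
C=K\cup\bigl((D\setminus\Int D_0)\times[-1,1]\bigr).
\]
The manifold $D\setminus\Int D_0$ is a connected cobordism from
$\d D_0$ to $\d D$, so it can be built from $1$--handles and
$2$--handles. This proves (1).

Passing tubes through one another at the chosen crossings gives an
embedding $e\colon D_0\to\Int D$, regularly homotopic to the
inclusion. Define
\[
K_0=K\cup\bigl((D\setminus\Int e(D_0))\times[-1,1]\bigr).
\]
This is again a product extension of $K$. It has the same $0$--handle
and $1$--handles as $C$, and its $2$--handles are attached along
$e(\gamma)$. These cancel the $1$--handles, whatever their framings,
which proves (2).

For (3), observe that each tube around an arc of $\gamma$ gives a
$1$--handle of $D_0\times[-1,1]$ over which the whole link $\gamma$
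runs exactly once. Cancel each $2$--handle of $K$ against one such
$1$--handle. We find that $K$ has only $0$--handles and $1$--handles,
so that it is a regular neighborhood of a graph.

Orient $X$ and $K_0$ compatibly with $K$. Each has a unique spin
structure. The two structures agree on $D_0\times[-1,1]$, because $e$
is regularly homotopic to the inclusion. They then agree on $K$, since
by excision $H^1(K,D_0\times[-1,1];\Z/2)=H^1(C,D\times[-1,1];\Z/2)=0$.

Now take any orientation-preserving embedding $j\colon K_0\to\Int X$.
Homotopic embeddings of a graph in a $4$--manifold are isotopic. After
an ambient isotopy, $j$ therefore agrees with the inclusion along the
core graph of $K$ and near its vertices. Along each edge, the two
normal framings differ by an element of $\pi_1SO(3)=\Z/2$. We may take
the graph to have one vertex, and then these elements vanish because
the spin structures agree. A further ambient isotopy makes $j|_K$ the
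inclusion.
\end{proof}

\begin{proposition}\label{prop:key}
Let $C$ be an AC manifold with boundary $Y$ and a disk suture,
embedded in the interior of a $4$--ball $B$. Let $P$ be the result of
puncturing $\V(C;B,C)$ along the sphere $\d B$. Then $(P,Y)$ is stably
equivalent to $(V_C,Y)$.
\end{proposition}

\begin{proof}
Take $K$ and $K_0$ from Lemma~\ref{lem:crossing}. Use part (3) to
embed $K_0$ in $B$, and also in $C$ with a collar added. For
$Q\in\{C,K,K_0\}$, let $P(Q)$ be $\V(Q;B,C)$ punctured along $\d B$,
together with the Legendrian $Y=\d C$. Puncturing replaces one
$3$--sphere in a $7$--manifold by another, so it affects neither
$\pi_1$ nor $c_1$. Thus each $P(Q)$ is a pair. By
Proposition~\ref{prop:product},
\[
P(K)\prec P(C)\qquad\text{and}\qquad P(K)\prec P(K_0).
\]
By Lemma~\ref{lem:confluence}, it suffices to show that
$(V_C,Y)\prec P(K_0)$.

Identify $K_0$ with the unit ball $B^4$, so that $f$ is the
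restriction of a small linear function. The complement of $K_0$ in $B$
is a collar. Hence $P(K_0)$ is obtained from $V_{B^4}$ by puncturing
along $\d B^4$ and attaching $T=C\setminus\Int K_0$ along $j^1f$.
Translating both Legendrians by $-j^1f$, we may instead puncture along
$j^1(-f)$ and attach $T$ along $\d B^4$.

The Legendrian $\d B^4$ is isotopic to the central fiber $S_0$ through
the conormals of concentric spheres. Under the hodograph
contactomorphism $ST^*\R^4\cong J^1S^3$, the fiber $S_0$ is the zero
section, and the other fibers are the $1$--jets of nonzero linear
functions. By Lemma~\ref{lem:germ}, the link $\d B^4\sqcup j^1(-f)$ is
therefore isotopic to $S_0\sqcup S_a$ for some $a\ne0$.

Puncturing along $S_a$ gives $V_{B'}$, where $B'$ is $B^4$ minus an
open ball around $a$. But $B'$ is a ball around $0$ with a $3$--handle
attached. Thus $(V_{B'},S_0)$ is obtained from
$(V_{B^4},S_0)\cong(V_{B^4},\d B^4)$ by a subcritical surgery in the
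complement of the Legendrian. Attaching $T$ along this Legendrian on
both sides gives $(V_C,Y)\prec P(K_0)$.
\end{proof}

\section{Corks in the four-sphere}\label{sec:proofs}

\subsection{Two linked fibers}

Suppose that $S^4=C_0\cup_YC_1$, where $C_0$ and $C_1$ are AC. Let
$\Lambda\subset ST^*S^4$ be the conormal of $Y$, cooriented out of
$C_0$ and into $C_1$, and parametrized by $Y$. Choose a chart
$\R^4\subset S^4$ in which $C_0$ is the half-space $\{u_4\le0\}$. Put
$x_0=-e_4\in C_0$ and $x_1=e_4\in C_1$. Using the flat metric of the
chart, define two Legendrian spheres for $0\le t\le3$:
\[
\Sigma^0_t=\{(x_0-(3-t)\nu,\ \nu):\nu\in S^3\},\qquad
\Sigma^1_t=\{(x_1+t\nu,\ \nu):\nu\in S^3\}.
\]
They are disjoint, since $|x_0-x_1|=2\ne3$. In the chart, $\Lambda$ is
given by $u_4=0$ and $\nu=e_4$. Both spheres miss it, since their
points with $\nu=e_4$ have $u_4=t-4$ and $u_4=t+1$, respectively.
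Hence $\Sigma^0_t\sqcup\Sigma^1_t$ is a Legendrian isotopy in the
complement of $\Lambda$.

At $t=0$, the sphere $\Sigma^1_0$ is the fiber $S_{x_1}$. Puncturing
along it gives $V_{B_0}$, where the ball $B_0\supset C_0$ is the
complement of a small open ball around $x_1$. At $t=3$, the sphere
$\Sigma^0_3$ is $S_{x_0}$, and puncturing along it similarly gives
$V_{B_1}$, with $B_1\supset C_1$.

\begin{lemma}\label{lem:link}
For suitable disk sutures on $C_0$ and $C_1$, there are
contactomorphisms
\begin{align*}
(V_{B_0},\ \Sigma^0_0\sqcup\Lambda)
&\cong(\V(C_0;B_0,C_0),\ \d B_0\sqcup Y),\\
(V_{B_1},\ \Sigma^1_3\sqcup\Lambda)
&\cong(\V(C_1;B_1,C_1),\ \d B_1\sqcup Y).
\end{align*}
\end{lemma}

\begin{proof}
We prove the first statement, writing $C=C_0$ and $B=B_0$. By
definition, $\V(C;B,C)$ is $V_B$ with the link
$\d B\sqcup\Psi_Y(j^1f)$. Here $\Psi_Y$ refers to a long collar
$Y\times[-N,N]\subset B$, which we place so that $\d C=Y\times\{-1\}$.
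By Lemma~\ref{lem:psi}, $\Lambda=\Psi_Y(j^11)$.

Let $D\subset Y$ be a small $3$--ball around the origin of the chart.
Prolong $D\times[-N,N]$ along the segment from the origin to $x_1$, to
a tube $D\times[-N,\infty)$ running out the end of $\hat B$. Extend
this tube to a collar $\d B\times[-N,\infty)$, lying in a thin
neighborhood of the tube and the end, whose part $s\ge0$ misses $C$.
In this way $D$ is a subset of both $Y$ and $\d B$.

Let $g\ge0$ be a radial bump function supported in $\Int D$, with
maximum $2$, and set $f=1-g$. This is a disk suture on $C$. Give $Y$
and $\d B$ metrics which agree on $D$, scale them up, and then take
$N$ large. By Lemma~\ref{lem:psi}(1), the maps $\Psi_Y$ and
$\Psi_{\d B}$ take jets over a neighborhood of the support of $g$ into
the tube, and they agree there.

Over $D$, we can now regard both components of the link as lying in
$J^1(\d B)$, where they are $j^10$ and $j^1f$. Move them through
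\[
j^1(\tau g)\ \sqcup\ j^1(f+\tau g),\qquad 0\le\tau\le1,
\]
keeping them fixed elsewhere. They remain disjoint, since the
difference of the two functions is always $f$. At $\tau=1$ the second
component is $\Lambda$. The first is $j^1g\subset J^1(\d B)$, and we
push it further to $j^1(g+\epsilon)$ for a fixed small $\epsilon>0$.

By Lemma~\ref{lem:psi}(2), if the metrics are large enough then
$j^1(g+\epsilon)$ is the conormal of a hypersurface close to
$s=-1-\log(g+\epsilon)$, cooriented toward the end of $\hat B$. In
$S^4$, it is thus the inward conormal of a ball consisting of a
neighborhood of $x_1$ and a finger along the tube, whose tip just
enters $C$. This ball is isotopic to the ball of radius $3$ around
$x_0$, through balls which contain $S^4\setminus\Int B$ and have
boundary transverse to $Y$. The inward conormals of these balls miss
$\Lambda$, and the last of them is $\Sigma^0_0$.

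For the second statement, exchange the roles of $C_0$ and $C_1$. Both
coorientations are now reversed, so the same argument applies with the
negatives of all the functions.
\end{proof}

\begin{proposition}\label{prop:sphere}
If $S^4=C_0\cup_YC_1$ with $C_0$ and $C_1$ AC, then
$(V_{C_0},Y)\cong(V_{C_1},Y)$.
\end{proposition}

\begin{proof}
Let $P$ be $ST^*S^4$ punctured along both $\Sigma^0_t$ and
$\Sigma^1_t$. The pair $(P,\Lambda)$ is independent of $t$. Taking
$t=0$, Lemma~\ref{lem:link} and Proposition~\ref{prop:key} show that
it is stably equivalent to $(V_{C_0},Y)$. Taking $t=3$, they show that
it is stably equivalent to $(V_{C_1},Y)$. Each $V_{C_i}$ bounds a
contractible $8$--manifold with handles of index at most $2$, so it is
a homotopy sphere. The result follows from Lemma~\ref{lem:confluence}
and Proposition~\ref{prop:cancel}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:closed}, \ref{thm:local}
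and \ref{thm:conormal}}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
First suppose that $C_0,C_1$ are as in Proposition~\ref{prop:sphere}.
By Lemma~\ref{lem:germ} and contact isotopy extension, we can make the
contactomorphism $V_{C_0}\to V_{C_1}$ equal to the identity near $Y$
in the charts $J^1Y$. Deleting $Y$ leaves a contactomorphism
$ST^*\hat C_0\to ST^*\hat C_1$ which is the identity for large $s$.
Truncate both ends at a large value of $s$, and shrink the two collars
in the same way. This gives the required map.

In general, Theorem~\ref{thm:cork} shows that $C_0$ and $C_1$ differ
by replacing one piece of this special kind with the other. Extend the
contactomorphism between the pieces by the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
If $X_0$ and $X_1$ are homeomorphic, write $X_i=E\cup_YC_i$ as in
Theorem~\ref{thm:cork}. The map from Theorem~\ref{thm:local}, extended
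by the identity over $E$, is a contactomorphism $ST^*X_0\to ST^*X_1$.

The domain $D^*X_i$ is $D^*C_i$ with the Weinstein cobordism $T^*E$
attached along $Y\subset V_{C_i}$. Since $D^*C_i$ is subcritical and
contractible, the Weinstein $h$--cobordism theorem deforms it to the
standard $8$--ball. Thus $D^*X_i$ is deformation equivalent to the
ball with $T^*E$ attached along a Legendrian embedding
$\iota_i\colon Y\to S^7$. By Proposition~\ref{prop:sphere},
$\iota_1=\Phi\circ\iota_0$ for a contactomorphism $\Phi$ of the
standard $S^7$.

After a contact isotopy, $\Phi$ is the identity on a small Darboux
ball. The complement of a point in $S^7$ is the standard $\R^7$, so
$\iota_0$ can be contracted into that ball. It follows that $\iota_0$
and $\iota_1$ are Legendrian isotopic, and hence that $D^*X_0$ and
$D^*X_1$ are deformation equivalent.

Conversely, if $D^*X_0$ and $D^*X_1$ are deformation equivalent, then
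$X_0$ and $X_1$ are homotopy equivalent. Being smooth, they are
homeomorphic by Freedman's theorem \cite{Fre}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conormal}]
Use the notation of Definition~\ref{def:twist}, with $F'=\phi(F)$. By
Theorem~\ref{thm:local}, the lift of $\phi$ extends to a
contactomorphism $\Phi$ of $ST^*X$. It is the identity outside
$ST^*B$, and $\Phi(\Lambda_F)=\Lambda_{F'}$. We can shrink $B$ to a
ball disjoint from $F$, so there is a compactly supported isotopy
$F_t$ with $F_0=F$ and $F_1\cap B=\emptyset$. Then $\Lambda_{F_t}$
joins $\Lambda_F$ to $\Lambda_{F_1}$, while $\Phi(\Lambda_{F_t})$
joins $\Lambda_{F'}$ to $\Phi(\Lambda_{F_1})=\Lambda_{F_1}$.
\end{proof}

\section{Examples and remarks}\label{sec:remarks}

\subsection{Exotic submanifolds}

A local cork twist of $F$ is always topologically isotopic to $F$.
Indeed, $\phi$ extends to a homeomorphism $C_0\to C_1$ by \cite{Fre},
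and the Alexander trick applies in $B$. To prove
Corollary~\ref{cor:examples}, we therefore only need local cork twists
which change the smooth isotopy class. The constructions below use
standard ideas from the theory of corks.

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Fix closed simply connected $X_0,X_1$ which are homeomorphic but not
diffeomorphic \cite{Don}, and write $X_i=E\cup_YC_i$ as in
Theorem~\ref{thm:cork}. Let $U$ be a copy of $-C_0$ with an open ball
removed. Both $U\cup_YC_0$ and $U\cup_YC_1$ are $4$--balls, and they
are diffeomorphic relative to the boundary by \cite{Cer}. So whenever
$C_0\subset X$ is surrounded by a copy of $U$, replacing $C_0$ with
$C_1$ gives back $X$. This defines a map $\phi$ as in
Definition~\ref{def:twist}, with $B=U\cup C_0$.

(1) Akbulut and Ruberman \cite[Theorem A and its proof]{AR} construct
an invertible homology cobordism $H$ starting at $Y$, such that
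$C_0\cup H$ and $C_1\cup H$ are not diffeomorphic. Since $H$ is
invertible, it embeds relative to $Y$ in a collar of $Y$ in $U$. Place
$B$ in $\R^4$ and let $F=\d(C_0\cup H)$. The compact regions bounded
by $F$ and $\phi(F)$ are $C_0\cup H$ and $C_1\cup H$, so these
hypersurfaces are not smoothly isotopic.

(2) The manifolds $E$ and $X_0\#(-C_0)$ are simply connected, with the
same homology sphere boundary and the same intersection form. They
become diffeomorphic relative to the boundary after connected sum with
$n$ copies of $S^2\times S^2$, for some $n$ \cite{Wal,Kre}. Thus $C_0$
is surrounded by a copy of $U$ in $X=X_0\#n(S^2\times S^2)$, where the
sum is taken in $E$. Let $F$ consist of the spheres
$S^2\times\{\mathrm{pt}\}$ in the $n$ summands. Surgery on $F$ gives
$X_0$, while surgery on $\phi(F)$ gives $E\cup C_1=X_1$. Hence the two
links are not smoothly isotopic.
\end{proof}

\subsection{Further remarks}

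Deformation equivalent Weinstein domains have exact symplectomorphic
completions \cite{CE}. Theorem~\ref{thm:closed} therefore places every
exotic copy of a closed simply connected $4$--manifold $X$ in $T^*X$
as an exact Lagrangian. One may compare this with the high-dimensional
counterexample to the nearby Lagrangian conjecture announced in
\cite{OAI}, where the Lagrangian is diffeomorphic to the base.

Our argument depends on the replaced piece being contractible. It
applies to cork twists in any $4$--manifold, but it says nothing about
$s$--cobordant manifolds which are not related by such twists. We also
do not know whether a local cork twist can change the smooth isotopy
class of a closed surface in $\R^4$. In particular, the results here
do not decide whether the conormal is a complete invariant of the
$2$--knots considered in the appendix to \cite{Ng}.

\end{document}
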